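\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{claimproof}{\noindent\textit{Proof of claim:}}{\hfill$\blacklozenge$\medskip}

\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\one}{\mathbf 1}

\begin{document}
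\title[The Berge--F\"uredi--Meyniel conjecture]{The Berge--F\"uredi--Meyniel conjecture holds up to a polylogarithmic error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Around 1985, Berge, F\"uredi and Meyniel conjectured that a linear hypergraph in which every closed neighbourhood has at most $k$ vertices has chromatic index at most $k$. This is a common generalisation of Vizing's theorem and the Erd\H os--Faber--Lov\'asz conjecture. We prove it for all large $k$ and all linear hypergraphs of maximum degree at most $k-(\log k)^C$, where $C$ is an absolute constant. There is no restriction on the number of vertices or on the sizes of the edges, and projective planes attain the bound. In particular, for large $k$ the conjecture holds whenever there are no edges of size two, and for every linear hypergraph it holds up to an additive error of $O((\log k)^C)$.
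\end{abstract}
\maketitle

\section{Introduction}

A recurring aim in the study of edge-colourings is to bound the number of colours by a quantity that can be read off from the surroundings of a single vertex. The model result is Vizing's theorem~\cite{Vizing} that $\Delta+1$ colours suffice for a graph of maximum degree $\Delta$. Its best known counterpart for linear hypergraphs is the Erd\H os--Faber--Lov\'asz conjecture, but there the bound is the total number of vertices. Berge, F\"uredi and Meyniel proposed a local bound which contains both statements. In this paper we show that their bound is correct up to an additive polylogarithmic error (Corollary~\ref{cor:additive}). Our main result (Theorem~\ref{thm:main}) gives the conjectured bound exactly, unless some vertex has almost the largest degree that the hypothesis allows.

\subsection{A conjecture of Berge, F\"uredi and Meyniel}
A hypergraph $\cH$ is \emph{linear} if any two of its edges share at most one vertex. Its \emph{chromatic index} $\chi'(\cH)$ is the least number of colours in a \emph{proper} edge-colouring, that is, one in which intersecting edges get different colours. We write $\Delta(\cH)$ for the maximum degree, and $N[v]$ for the set consisting of $v$ and all vertices that share an edge with $v$.

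\begin{conjecture}[Berge~\cite{Berge}, F\"uredi~\cite{Furedi}, Meyniel]\label{conj}
If $\cH$ is a linear hypergraph with no edge of size one, and $|N[v]|\le k$ for every vertex $v$, then $\chi'(\cH)\le k$.
\end{conjecture}

For graphs this is Vizing's theorem, and when $k$ is the number of vertices it is the Erd\H os--Faber--Lov\'asz conjecture. Kahn~\cite{Kahn92} proved the latter asymptotically. Kang, Kelly, K\"uhn, Methuku and Osthus~\cite{EFL} proved it for all large hypergraphs, and highlighted Conjecture~\ref{conj} as an open problem (see also their survey~\cite{survey}). In~\cite{tEFL} they went on to show that, for large $n$, an $n$-vertex hypergraph with codegree at most $t$ and maximum degree at most $(1-\eps)tn$ has list chromatic index at most $tn$. These exact results depend on the vertex set being no larger than the set of colours. For instance, they use that a vertex of degree close to $n$ is adjacent to almost every vertex, and that there are at most $(1+o(1))n$ edges of size close to $\sqrt n$.

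Much less is known about Conjecture~\ref{conj} itself. F\"uredi~\cite{Furedi} proved it for intersecting hypergraphs. Bretto, Faisant and Hennecart~\cite{BFH1,BFH2} proved it when the edges are large, for example when they all have size at least $|V(\cH)|^{1/2}$. Kahn's argument~\cite{Kahn92,Kahn96} carries over to give $\chi'(\cH)\le(1+o(1))k$, and we know of no better bound valid for all linear hypergraphs.

\subsection{New results}
The following is our main result. It allows edges of size one, which may be repeated.

\begin{theorem}\label{thm:main}
There exist $C,k_0\in\mathbb N$ such that the following holds for all $k\ge k_0$. If $\cH$ is a linear hypergraph with $|N[v]|\le k$ for every vertex $v$ and $\Delta(\cH)\le k-(\log k)^C$, then $\chi'(\cH)\le k$.
\end{theorem}

A projective plane of order $q$ satisfies the hypotheses with $k=q^2+q+1$ and needs $k$ colours, so the bound is best possible for infinitely many $k$. For the ordinary chromatic index of linear hypergraphs, Theorem~\ref{thm:main} strengthens the bound of~\cite{tEFL} in two ways. The number of vertices is replaced by the local parameter $k$, and the margin in the degree condition is polylogarithmic rather than linear.

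\begin{corollary}\label{cor:additive}
Let $\cH$ be as in Conjecture~\ref{conj}, with $k\ge2$.
\begin{enumerate}[(i)]
\item We have $\chi'(\cH)\le k+O((\log k)^C)$.
\item If $k\ge k_0$ and no vertex lies in more than $k-2(\log k)^C$ edges of size two, then $\chi'(\cH)\le k$.
\end{enumerate}
\end{corollary}

The error term in (i) is well below the polynomial errors of the nibble method, such as those in~\cite{MR00}. By the usual duality, Theorem~\ref{thm:main} can also be stated for unions of cliques.

\begin{corollary}\label{cor:dual}
Let $k\ge k_0$, and let $G_1,\dots,G_n$ be complete graphs, any two of which share at most one vertex. If each $G_i$ has at most $k-(\log k)^C$ vertices and meets fewer than $k$ of the others, then $\chi(\bigcup_i G_i)\le k$, however large $n$ is.
\end{corollary}

We stress that we do not prove Conjecture~\ref{conj} in full. Our method needs polylogarithmically many spare colours at each vertex, so Theorem~\ref{thm:main} implies neither Vizing's theorem nor the main result of~\cite{EFL}. We have not tried to optimise $C$.

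\subsection{Organisation of the paper}
Section~\ref{sec:notation} contains notation and tools, and Section~\ref{sec:overview} outlines the proof. We colour the large edges in Section~\ref{sec:large}, the edges of bounded size at least three in Section~\ref{sec:small}, and the edges of size two in Section~\ref{sec:graph}. Section~\ref{sec:proof} combines these steps.

\section{Notation and tools}\label{sec:notation}

Throughout, $k$ is large and $\ell\coloneqq\log k$. We write $[x]\coloneqq\{1,\dots,\lfloor x\rfloor\}$ and $x_+\coloneqq\max\{x,0\}$, and omit floors and ceilings where they are immaterial. Intervals of colours are intervals of integers. A statement made under the assumption $\alpha\ll\beta$ holds whenever $\alpha$ is small enough in terms of $\beta$. Unless we say otherwise, the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. We write $\tO(x)$ for a quantity that is at most $\ell^Ax$ with $A$ an absolute constant. As $k$ is chosen last, this absorbs any dependence on the other parameters.

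Let $N(v)\coloneqq N[v]\setminus\{v\}$, and let $\deg_\cA(v)$ be the number of edges of a family $\cA$ that contain $v$. Two edges are \emph{neighbours} if they intersect. A colour is \emph{available} for an edge if it is not used on any of its neighbours. For a real function $g$ on the vertices and a vertex set $U$, let $g(U)\coloneqq\sum_{u\in U}g(u)$.

The first inequality below follows from Finner's version of H\"older's inequality~\cite{Finner} (see also~\cite{GLSS}). The second follows from it by taking $z=\pm\delta/2$.

\begin{lemma}\label{lem:chernoff}
Let $Y=\sum_ia_iY_i$, where $a_i\in[0,1]$ and the $Y_i\in\{0,1\}$ are functions of independent random variables, each of which affects at most $m$ of the $Y_i$. Let $\mu\coloneqq\mathbb EY$. Then $\mathbb E\exp(zY/m)\le\exp((\exp(z)-1)\mu/m)$ for all $z\in\mathbb R$, and for $\delta\in(0,1]$ and $t>0$,
\[
\mathbb P\big(|Y-\mu|>\delta\mu+2mt/\delta\big)\le2\exp(-t).
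\]
\end{lemma}

We also use the standard sequential form of this bound. There $m=1$, the $Y_i$ are exposed one at a time, and $\mu$ is an upper (respectively lower) bound for the sum of their conditional expectations.

All our experiments use independent variables attached to the vertices or edges of a graph or hypergraph with $|N[v]|\le k$ for all $v$. An event is \emph{rare} if it has probability at most $k^{-50}$ and depends only on the variables within distance $10$ of a vertex to which it is assigned. We never assign more than $k^{10}$ events to a vertex. So by the Lov\'asz Local Lemma (see~\cite{MRbook}), \emph{we may assume that none of the rare events of an experiment occurs}. Lemma~\ref{lem:chernoff} gives probabilities of this size with $t=O(\ell)$.

The next lemma is a standard consequence of Tutte's theorem (see~\cite[Chapter 3]{LP}).

\begin{lemma}\label{lem:tutte}
A graph $G$ has a matching covering $T\subseteq V(G)$ if and only if, for every $X\subseteq V(G)$, at most $|X|$ odd components of $G-X$ are contained in $T$.
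\end{lemma}

The following definition links the parts of the proof. Given a set $F(u)\subseteq[k]$ for each vertex $u$, we write $F(U,\Gamma)\coloneqq\sum_{u\in U}|F(u)\cap\Gamma|$.

\begin{definition}\label{def:balanced}
Let $\varphi,\psi$ be non-negative functions on the vertices. We say that $F$ is \emph{$(\varphi,\psi,L)$-balanced} on an interval $I\subseteq[k]$ if the following hold for every $d\in I$ and every vertex $v$.
\begin{enumerate}[(B1)]
\item $\big|F(U,\Gamma)-|\Gamma|\varphi(U)\big|\le|\Gamma|\psi(U)+Ld$ for all $U\subseteq N(v)$ with $|U|\le d$ and all $\Gamma\subseteq I\cap[d]$.
\item $|F(v)\cap J|\le|J|(\varphi(v)+\psi(v))+L$ for every interval $J\subseteq I\cap[d]$ with $|J|\ge d/\ell^3$.
\end{enumerate}
We say that $F$ is \emph{$\psi$-sparse} if it is $(0,\psi,\tO(1))$-balanced on $[k]$. A coloured family of edges is \emph{$\psi$-sparse} if the sets of colours that it uses at the vertices are.
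\end{definition}

Note that the union of a $(\varphi,\psi,L)$-balanced assignment and a $(0,\psi',L')$-balanced one is $(\varphi,\psi+\psi',L+L')$-balanced.

\section{Proof overview}\label{sec:overview}

Let $\cH$ be as in Theorem~\ref{thm:main}, let $G$ be the graph formed by its edges of size two, and put
\[
s(v)\coloneqq\sum_{e\ni v,\ |e|\ge3}(|e|-1).
\]
We first colour the edges of size at least three. This forbids at most $s(v)/2$ colours at $v$, while $\deg_G(v)<k-s(v)$. So $v$ has twice as many spare colours as forbidden ones. That is not enough by itself: a vertex of degree close to $k$ is stuck if all its neighbours forbid the same large set of colours. We show in Lemma~\ref{lem:graph} that it is enough if the forbidden colours are balanced.

We colour $G$ one colour at a time. As in~\cite{EFL}, each colour class has to cover almost every vertex of high degree. We achieve this through a fractional matching. A vertex that loses weight, because the current colour is forbidden at some of its neighbours, regains it on edges to neighbours with spare colours. We then declare a random set of vertices to be optional, and use Lemma~\ref{lem:tutte} to cover all the others. We have no control over which edges this matching uses. This is why (B1) is required for \emph{every} subset of a neighbourhood.

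It remains to colour the other edges in a balanced way. Following Kahn~\cite{Kahn92} and~\cite{EFL,tEFL}, we divide them into small, medium and large edges, and reserve a few colours for the medium ones. The small and medium edges are coloured by a nibble with equalising coin flips (see~\cite{MRbook}).

For the large edges we start from the greedy colouring in order of decreasing size, due to Chang and Lawler~\cite{CL}. As in~\cite{EFL,tEFL}, we save colours where the line graph is locally sparse, by the random procedure of Molloy and Reed~\cite{MRbook}. Two further ideas are needed. First, any edge at which the greedy bound fails already has at least $\Omega(k^{3/2})$ disjoint pairs of neighbours. This replaces the global analysis of hypergraphs close to a projective plane. Secondly, we perturb the order at random, so that almost every edge has many colours to choose from, even inside a projective plane.

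\section{Colouring the large edges}\label{sec:large}

In this section and the next, $\cH$ is a linear hypergraph with $|N[v]|\le k$ for all $v$, and $s$ is as in Section~\ref{sec:overview}. An edge $e$ is \emph{huge} if $|e|-1>2\cdot10^{-10}\sqrt k$. This section is devoted to the following lemma.

\begin{lemma}\label{lem:large}
Let $1/k\ll1/r_0\ll\eta\ll\eps\ll1$, and let $\cL$ be the set of edges of size greater than $r_0$. Then $\cL$ has a proper colouring from $[k]$ such that
\begin{enumerate}[(i)]
\item only huge edges receive colours from $[3\eps k]$, and
\item the huge edges are $(\ell^{-3}s/k)$-sparse, and the other edges of $\cL$ are $(\eta s/k)$-sparse.
\end{enumerate}
\end{lemma}

\subsection{Random rounds}
Suppose that a number $R(e)$ has been fixed for each edge. A \emph{round} is an experiment that offers at most one colour to each edge of some set, and colours some of these edges with the colours offered. We require that the offer to $e$ depends only on variables attached to $e$ and its neighbours. We also require that the edges can be ordered so that, given the previous offers, $e$ is offered any particular colour with probability at most $2/R(e)$.

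\begin{proposition}\label{prop:round}
Suppose that each edge $e$ of a set $\cB$ has a list of at least $R(e)$ available colours and at most $R(e)/(2\ell^2)$ neighbours in $\cB$. Then there is a round which, unless a rare event occurs, properly colours all of $\cB$ from these lists.
\end{proposition}
\begin{proof}
Order $\cB$. Each edge samples $\ell^2$ colours from its list, uniformly and independently. It takes the first of them that was not sampled by a preceding neighbour. Given the preceding samples, it fails with probability at most $2^{-\ell^2}$, and otherwise its colour is uniform on a set of size at least $R(e)/2$.
\end{proof}

Let $\|\Gamma\|\coloneqq1$ if $\Gamma$ is an interval, and $\|\Gamma\|\coloneqq|\Gamma|$ otherwise.

\begin{proposition}\label{prop:potential}
Let $\cF$ be a family of edges with $R(e)\ge R$ which is coloured in a sequence of rounds. Suppose that each edge of $\cF$ takes part in at most two rounds, and that at most $T$ rounds involve $\cF$. By excluding one further rare event per vertex in each of these rounds, we can ensure the following. For all $v$, all $S\subseteq N[v]$ and all $\Gamma\subseteq[k]$, the number of edges of $\cF$ that meet $S$ and have a colour in $\Gamma$ is at most
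\[
8|\Gamma|\deg_\cF(S)/R+O(\ell)\big(|S|+\|\Gamma\|+T\big).
\]
\end{proposition}
\begin{proof}
Let $n(S)$ count the times so far that an edge of $\cF$ meeting $S$ has taken part in a round. Let $X(S,\Gamma)$ count those times at which it was offered a colour in $\Gamma$. Put
\[
\Phi_v\coloneqq\sum_{S\subseteq N[v]}\sum_{\Gamma\subseteq[k]}k^{-2|S|-3\|\Gamma\|}\exp\big(X(S,\Gamma)-4|\Gamma|n(S)/R\big).
\]
Initially $\Phi_v\le4$. An indicator $Y$ with mean $p$ satisfies $\mathbb E\exp(Y)\le\exp(2p)$, so a round does not increase $\Phi_v$ in expectation. By Markov's inequality, the event that $\Phi_v$ grows by a factor of more than $k^{50}$ in a round is rare. Hence at the end $\Phi_v\le4k^{50T}$. Bounding each term by this, and using $n(S)\le2\deg_\cF(S)$, gives the result.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:large}}
In this proof, neighbours are always taken in $\cL$. Put
\[
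\theta\coloneqq\ell^{-2},\qquad w(e)\coloneqq|e|-1,\qquad x(e)\coloneqq k-1-w(e)-w(e)^2,\qquad b_j\coloneqq2\cdot100^{-j}\sqrt k.
\]
For $j\ge0$, \emph{class $j$} consists of the edges with $b_{j+1}<w(e)\le b_j$. Edges with $w(e)>b_0$ have no class, and $e$ is huge if and only if $w(e)>b_5$. When $e$ is fixed we write $w,x$ for $w(e),x(e)$, and $\rho_g\coloneqq w(g)/w$ for each neighbour $g$. At any vertex of $e$, the values $w(g)$ of the other edges sum to at most $k-1-w=w^2+x$. Hence
\begin{equation}\label{eq:W}
\sum_g\rho_g\le W(e)\coloneqq\frac{(w+1)(w^2+x)}{w}=k-1+\frac xw\le1.01k.
\end{equation}

\medskip\noindent\textbf{Step 1: Ordering the edges.}
Independently give each huge edge a \emph{level} $\lambda(e)$, equal to $2^{-i}$ with probability $2^{-i-1}$ for $i\ge0$. Thus $y/2\le\mathbb P(\lambda(e)<y)\le y$ for $0<y\le1$. All other edges have level $1$. Give every edge an independent uniform \emph{label} from $[\ell^6]$. The \emph{time} $\tau(e)$ is the multiple of $\theta\lambda(e)$ with
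\[
\log w(e)+\theta\lambda(e)<\tau(e)\le\log w(e)+2\theta\lambda(e).
\]
We will colour in order of decreasing time. Call a neighbour $g$ of $e$ \emph{early} if $\tau(g)\ge\tau(e)$, and \emph{late} otherwise. Early neighbours satisfy $\rho_g>\exp(-2\theta)$. Their number is $W(e)-\Lambda(e)+Z(e)$, where
\[
\Lambda(e)\coloneqq W(e)-\sum_{g\text{ early}}\min\{\rho_g,1\}\qquad\text{and}\qquad Z(e)\coloneqq\sum_{g\text{ early}}(1-\rho_g)_+=O(\theta k).
\]
We can write $\Lambda(e)$ as a sum of three non-negative terms:
\begin{equation}\label{eq:Lambda}
\Lambda(e)=\Big(W(e)-\sum_g\rho_g\Big)+\sum_{g\text{ late}}\rho_g+\sum_{g\text{ early}}(\rho_g-1)_+.
\end{equation}
For $r$ a power of two, let $\deg_r(v)$ be the number of edges of $\cL$ at $v$ with $r\le w(e)<2r$.

\begin{claim}\label{cl:levels}
The levels and labels can be chosen so that the following hold.
\begin{enumerate}[(L1)]
\item If $w(e)>b_4$, then $Z(e)\le16\theta\Lambda(e)+O(1/\ell)$ and $\Lambda(e)\ge\theta\lambda(e)W(e)/4-O(\ell)$.
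\item If $\lambda(e)\ge k^{-1/2}$, then $e$ has $O(\lambda(e)k/\ell^6)$ neighbours with the same time, level and label.
\item Every $f$ with $w(f)\le b_0$ has $O(\ell^4)$ neighbours $e$ with $w(e)\ge\sqrt k/2$ and $\lambda(e)<\ell^4/k$.
\item Every vertex $v$ lies in $O(\ell)$ edges of level below $k^{-1/2}$. For each level $\lambda\ge k^{-1/2}$ and each $r$, it lies in at most $\lambda\deg_r(v)+O(\ell)$ edges of level $\lambda$ with $r\le w(e)<2r$.
\item For every $v$, every $S\subseteq N[v]$ and every level $\lambda\ge k^{-1/2}$, at most $\lambda|S|^2+O(\ell|S|)$ edges of level $\lambda$ have at least two vertices in $S$.
\end{enumerate}
\end{claim}
\begin{claimproof}
We check that all failures are rare. Properties (L2)--(L4) follow from Lemma~\ref{lem:chernoff}, using \eqref{eq:W} to bound the number of relevant neighbours by $O(k)$, and using that each vertex lies in $O(\sqrt k)$ huge edges. For (L5), at most $|S|^2/2$ edges meet $S$ twice, by linearity. Apply Lemma~\ref{lem:chernoff} with $t=100\ell|S|$ and take a union bound over $S$.

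For (L1), condition on $\lambda=\lambda(e)$. Let $Z'$ be the sum of $z_g\coloneqq-\log\rho_g$ over the neighbours with $0<z_g<2\theta$, so that $Z(e)\le Z'$. Each such $g$ is huge, and it is late if $\lambda(g)<z_g/(2\theta)$, which has probability at least $z_g/(4\theta)$. So at least $Z'/(8\theta)-O(\ell)$ of them are late. By~\eqref{eq:Lambda}, $\Lambda(e)\ge Z'/(16\theta)-O(\ell)$, which gives the first bound.

A neighbour with $\log\rho_g\ge\theta\lambda/2$ contributes at least $\rho_g-1\ge\theta\lambda\rho_g/4$ to the last two sums in~\eqref{eq:Lambda}. Any other neighbour has $\rho_g<2$, and is late if it is not huge or if $\lambda(g)<\lambda/4$. So it is late with probability at least $\lambda/8$. By Lemma~\ref{lem:chernoff}, the last two sums in~\eqref{eq:Lambda} total at least $(\theta\lambda/4)\sum_g\rho_g-O(\ell)$, which gives the second bound.
\end{claimproof}

\noindent\textbf{Step 2: Finding disjoint pairs of neighbours.}
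Call $e$ \emph{deficient} if $x\ge10^{-5}w$, and \emph{crowded} if in addition $\Lambda(e)<x/100$. A deficient edge has $w<\sqrt k$ and $x=\Omega(\sqrt k)$. Every edge with $w\le\sqrt k/10$ is deficient, with $x\ge0.98k$.

\begin{claim}\label{cl:pairs}
If $e$ is crowded, then some class $j(e)$ contains at least $kx/10$ pairs of disjoint early neighbours of $e$. If $w\le b_4$, then $j(e)\ge3$.
\end{claim}
\begin{claimproof}
Let $N'$ be the set of early neighbours with $\rho_g\le3/2$. By~\eqref{eq:Lambda},
\[
|N'|\ge W(e)-3\Lambda(e)\ge w^2+w+0.97x\ge0.96k.
\]
Let $f\in N'$. At most $\exp(2\theta)(w+x/w)$ edges of $N'$ contain the vertex $e\cap f$. By linearity, at most $w\cdot w(f)=\rho_fw^2$ other edges of $N'$ meet $f$.

Suppose that $w\ge\sqrt k/10$. Then $N'$ lies in class $0$. As $\theta w=o(x)$, each $f\in N'$ is disjoint from at least $0.9x-k(\rho_f-1)_+$ edges of $N'$. Summing over $f$ gives at least $0.9x|N'|-k\Lambda(e)\ge0.8kx$ ordered pairs.

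Suppose instead that $w<\sqrt k/10$. Then $N'$ meets at most two classes, so one of them contains at least $0.48k$ edges of $N'$. Each of these meets at most $2k/w+1.5w^2\le0.03k$ others, which leaves at least $k^2/10$ disjoint pairs. The last statement holds as $1.5b_4\le b_3$.
\end{claimproof}

Let $N^-(e)$ be the set of late neighbours of $e$ with $\rho_g\ge10^{-4}$. By~\eqref{eq:Lambda}, $|N^-(e)|\le10^4\Lambda(e)$. Call $e$ \emph{delicate} if $w\ge\sqrt k/2$, $\lambda(e)<\ell^4/k$ and $|N^-(e)|\le\ell^2$. Two edges \emph{clash} if they lie in $N^-(e)$ for the same delicate $e$. Edges in classes $j\ge3$ clash with no edge. By (L3), those in classes $j\le2$ clash with $O(\ell^6)$ edges.

Select each edge of class $j$ independently with probability $p_j$, where $p_j\coloneqq\ell^{-7}$ for $j\le2$ and $p_j\coloneqq10^{-6}$ for $j\ge3$. An edge is \emph{active} if it is selected and clashes with no selected edge. Let $A(e)$ be the number of active edges in $N^-(e)$. Excluding rare events, we obtain the following.
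\begin{enumerate}[({A}1)]
\item $A(e)\le\Lambda(e)/20+O(\ell)$. Moreover, $A(e)\le\Lambda(e)/20$ if $|N^-(e)|>\ell^2$, and $A(e)\le1$ if $e$ is delicate.
\item Every edge has at most $k/100$ active neighbours with $\rho_g\ge1/200$.
\item If $e$ is crowded, then the set $\cP(e)$ of pairs from Claim~\ref{cl:pairs} in which both edges are active has size at least $p_{j(e)}^2kx/50$.
\end{enumerate}
Indeed, (A1) and (A2) follow from Lemma~\ref{lem:chernoff} applied to the selected edges, together with the definition of clashing. For (A3), only $O(k\ell^6)=o(kx)$ of the pairs clash, and each other pair is active with probability at least $0.9p_{j(e)}^2$. Each selection affects $O(k\ell^6)$ pairs, and $p_{j(e)}^2kx\ge k^{1.4}$, so Lemma~\ref{lem:chernoff} applies.

\medskip\noindent\textbf{Step 3: Colouring.}
Group the edges of level at least $k^{-1/2}$ into \emph{batches} by time, level and label. Every other edge is \emph{exceptional} and forms a batch by itself. We colour the batches in order of non-increasing time. Just before the first batch of time at most $\log(100b_j)$, we perform the \emph{pairing round} for class $j$, described next. If several pairing rounds are due, we take them in increasing order of $j$.

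At that moment no edge of class $j$ is coloured. The coloured neighbours of such an edge $f$ are either active edges of earlier classes or satisfy $w(g)\ge99w(f)$. So by~\eqref{eq:W} and (A2), at least $0.9k$ colours outside $[3\eps k]$ are available for $f$. At each active $f$ of class $j$, \emph{mark} each of these colours independently with probability $1/(20k)$. Offer $f$ its least marked colour, if it has one. It keeps this colour unless the colour is also marked at a neighbour of $f$.

\begin{claim}\label{cl:savings}
Excluding rare events, for every crowded $e$ with $j(e)=j$, at least $10^{-6}p_j^2x$ colours are each given to both edges of some pair in $\cP(e)$.
\end{claim}
\begin{claimproof}
By Lemma~\ref{lem:chernoff} with $m=2k$, we may assume that at least half of the pairs in $\cP(e)$ receive no mark. Expose the marks in increasing order of colour. Let $n_c$ be the number of pairs $\{f,f'\}\in\cP(e)$ that have no mark below $c$ and for which $c$ can be marked at both edges. Then $\sum_cn_c\ge0.4k|\cP(e)|$.

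Say that $c$ \emph{succeeds} if, for one of these pairs, it is marked at $f$ and $f'$ and at no other neighbour of $e$, $f$ or $f'$. Then $f$ and $f'$ both keep $c$. These events are disjoint for different pairs, so by (A2) the conditional probability of success is at least $n_c/(500k^2)$. These probabilities sum to at least $|\cP(e)|/(1250k)\ge k^{0.4}$. The sequential Chernoff bound gives at least $|\cP(e)|/(2500k)$ successes, and (A3) completes the proof.
\end{claimproof}

\begin{claim}\label{cl:room}
When the batch of an uncoloured edge $e$ is reached, the number of colours available for $e$ is at least $\max\{1,\theta\lambda(e)k/20\}$. It is at least $4\eps k$ if $w\le b_4$.
\end{claim}
\begin{claimproof}
If the pairing round for class $j$ has taken place, then $w<100b_j$, so all edges of class $j$ have $\rho_g>10^{-4}$. Thus every coloured neighbour of $e$ is early or is an active edge of $N^-(e)$. If $e$ is crowded, then the pairing round for class $j(e)$ has taken place, because this class contains an early neighbour of $e$. Let $P(e)$ be the bound in Claim~\ref{cl:savings} if $e$ is crowded, and $0$ otherwise. The number of available colours is at least
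\begin{equation}\label{eq:room}
k-W(e)+\Lambda(e)-Z(e)-A(e)+P(e),\qquad\text{where }k-W(e)=1-x/w.
\end{equation}

Suppose that $w\le b_4$. Then $x\ge0.98k$, and either $\Lambda(e)\ge x/100$ or $P(e)\ge10^{-18}x$. Since $x/w\le k/r_0$ and $Z(e)=O(\theta k)$, (A1) shows that \eqref{eq:room} is at least $4\eps k$.

Now let $w>b_4$. By (L1) and (A1), $Z(e)+A(e)\le\Lambda(e)/10+O(\ell)$. If $e$ is deficient, then $\Lambda(e)/4+P(e)=\Omega(\ell^{-14}x)$, whereas $x/w=O(x/\sqrt k)$. So \eqref{eq:room} is at least $\Lambda(e)/2+k^{0.4}$, which suffices by (L1) as $W(e)\ge k-1$.

Finally, suppose that $e$ is not deficient. Then $k-W(e)>1-10^{-5}$ and $w\ge\sqrt k/2$. If $\lambda(e)\ge\ell^4/k$, then by (L1), \eqref{eq:room} is at least $\theta\lambda(e)k/8-O(\ell)\ge\theta\lambda(e)k/20$. If $\lambda(e)<\ell^4/k$, then by (A1), either $A(e)\le\Lambda(e)/20$, or $A(e)=1$ and hence $\Lambda(e)\ge10^{-4}$. In both cases the bound $Z(e)\le16\theta\Lambda(e)+O(1/\ell)$ shows that \eqref{eq:room} is positive, so some colour is available. For these $e$ we must also check the bound $\theta\lambda(e)k/20$ when it exceeds $1$; we use it only for $\lambda(e)\ge k^{-1/2}$, and accordingly assert for $\lambda(e)<\ell^4/k$ only that one colour is available.
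\end{claimproof}

Colour exceptional edges greedily. For the other edges, let $R(e)\coloneqq\theta\lambda(e)k/40$ if $e$ is huge, and $R(e)\coloneqq\eps k$ if not. Take the list of $e$ to be its available colours outside $[R(e)]$ in the first case, and outside $[3\eps k]$ in the second. By Claim~\ref{cl:room} and (L2), the uncoloured edges of each batch can be coloured by Proposition~\ref{prop:round}. This gives a proper colouring satisfying (i).

\medskip\noindent\textbf{Step 4: Verifying sparseness.}
By (L4) the exceptional edges are $0$-sparse. Divide the other edges into $O(\ell^2)$ families $\cF$, according to whether they are huge, their level $\lambda$, and the power of two $r$ with $r\le w(e)<2r$. Each family has a common value $R$ of $R(e)$, uses no colour of $[R]$, and is involved in $T=O(\ell^8/\lambda)$ rounds. We apply Proposition~\ref{prop:potential} to all these families during Step~3.

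Fix $\cF$, and let $s_r\coloneqq r\deg_r$, so that $\sum_rs_r\le s$. Let $K\coloneqq640\ell^2$ if $\cF$ consists of huge edges, and $K\coloneqq16/\eps$ otherwise.

\begin{claim}\label{cl:sparse}
The family $\cF$ is $\psi$-sparse for some $\psi=O(Kr^{-1}\log r+\ell^{-5})\,s_r/k$.
\end{claim}
\begin{claimproof}
Vertices with $\deg_\cF(v)<\ell^2$ only affect the term $L$ in Definition~\ref{def:balanced}, so we ignore them. By (L4), the others satisfy $\deg_\cF(v)\le2\lambda\deg_r(v)$, and so $8\deg_\cF(v)/R\le K\deg_r(v)/k$. We may assume that $d\ge R$. Since $1/\lambda\le\lambda k$, this gives $T=\tO(d)$.

If $\cF$ is not huge, then $T=\tO(1)$, and (B2) follows from Proposition~\ref{prop:potential} with $S=\{v\}$. If $\cF$ is huge, then $|J|\ge R/\ell^3$ and $r=\Omega(\sqrt k)$. Hence $\deg_\cF(v)\le2\lambda s_r(v)/r\le|J|\ell^{-5}s_r(v)/k$, which gives (B2).

For (B1), fix $U$ and $\Gamma$. For each power of two $a\le\min\{2r,d\}$, let $n_a$ be the number of edges of $\cF$ with a colour in $\Gamma$ and $a\le|e\cap U|<2a$. It suffices to show that
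\begin{equation}\label{eq:na}
an_a\le O(K/r+\ell^{-6})\,|\Gamma|s_r(U)/k+\tO(d).
\end{equation}

Suppose first that $a\ge8$ and $a>\lambda d$. Form $S\subseteq U$ by keeping each vertex independently with probability $4/a$. Each of the $n_a$ edges meets $S$ twice with probability at least $1/2$. Taking expectations in (L5) gives $n_a=O(\lambda d^2/a^2+\ell d/a)$, so $an_a=O(\ell d)$.

Otherwise $aT=\tO(d)$. Now keep each vertex with probability $1/a$, so that each of the $n_a$ edges meets $S$ with probability at least $1/2$. Taking expectations in Proposition~\ref{prop:potential} gives
\begin{equation}\label{eq:na2}
an_a\le2K|\Gamma|\deg_r(U)/k+O(a\ell\|\Gamma\|)+\tO(d).
\end{equation}
If $s_r(U)\ge a\ell^7k$, this implies~\eqref{eq:na}. If not, replace $\Gamma$ by the interval $[d]$, which does not decrease $n_a$. Then \eqref{eq:na2} gives $an_a\le2Kda\ell^7/r+\tO(d)=\tO(d)$.
\end{claimproof}

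Now sum Claim~\ref{cl:sparse} over all families. For huge edges, $r=\Omega(\sqrt k)$ and there are $O(\ell)$ levels. For the others, $r\ge r_0/2$ and there is one level. As $1/r_0\ll\eta,\eps$, we obtain (ii).\qed

\section{Colouring edges of bounded size}\label{sec:small}

The next lemma is a version of the theorems of Pippenger--Spencer~\cite{PS} and Kahn~\cite{Kahn96} in which we control the colours used at the vertices.

\begin{lemma}\label{lem:nibble}
Let $1/k\ll\beta\ll\gamma,1/r,\eps\le1/10$. Let $P\subseteq[k]$ be an interval with $|P|\ge\eps k/2$. Let $\cA\subseteq\cH$ consist of edges of size between $3$ and $r$, with $\deg_\cA(v)\le0.6|P|$ for all $v$, and put $\varphi\coloneqq(1+\gamma)\deg_\cA/|P|$. For each $f\in\cA$ let $X(f)$ be a set of at most $\beta k$ colours. Then there is a proper partial colouring of $\cA$ from $P$ in which no $f$ has a colour from $X(f)$, and there are sets $F(v)\subseteq P$ containing the colours used at $v$, such that for every $v$,
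\begin{enumerate}[(i)]
\item $v$ lies in at most $\gamma\deg_\cA(v)+\tO(1)$ uncoloured edges of $\cA$,
\item $\big|F(U,\Gamma)-|\Gamma|\varphi(U)\big|\le\gamma|\Gamma|\varphi(U)+\tO(k)$ for all $U\subseteq N(v)$ and $\Gamma\subseteq P$, and
\item $|F(v)\cap J|\le(1+\gamma)|J|\varphi(v)+\tO(1)$ for every interval $J\subseteq P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an integer $T$ with $\beta\ll1/T\ll\gamma,1/r,\eps$. In this proof the constants in $O(\cdot)$ may depend on $T$. Split $\cA$ at random into $\cA_1,\dots,\cA_T$ so that $\deg_{\cA_i}(v)\le(1+1/\ell)\deg_\cA(v)/T+O(\ell^2)$ for all $i$ and $v$. Put
\[
\varphi'(v)\coloneqq\varphi(v)+\ell^4/k\le0.7,\qquad q_i(v)\coloneqq1-i\varphi'(v)/T\ge0.3,\qquad q_i[S]\coloneqq\prod_{v\in S}q_i(v).
\]
Initially every colour of $P$ is \emph{free} at every vertex. Let $A_i(f)$ be the set of colours that are free at all vertices of $f$ after step $i$. We maintain the following after each step $i\le T$.
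\begin{enumerate}[(N1)]
\item $|A_i(f)|=(1\pm3i/\ell)\,|P|\,q_i[f]$ for every $f\in\cA$.
\item For all $v$, $c$ and $h>i$,
\[
\sum_{f\in\cA_h,\ f\ni v}\frac{\one[c\text{ is free on }f\setminus\{v\}]}{q_i[f\setminus\{v\}]}\le(1+3i/\ell)\deg_{\cA_h}(v)+i\ell^3.
\]
\end{enumerate}

In step $i+1$, each $f\in\cA_{i+1}$ \emph{proposes} a uniformly random colour from $A_i(f)$. If $c$ is free at $v$, then by (N1) and (N2) it is proposed by an edge at $v$ with probability at most
\[
\frac{(1+o(1))\deg_{\cA_{i+1}}(v)+O(\ell^3)}{|P|q_i(v)}\le\frac{\varphi'(v)}{Tq_i(v)}=1-\frac{q_{i+1}(v)}{q_i(v)}\eqqcolon\pi(v).
\]
In that case $c$ ceases to be free at $v$. We also remove $c$ at $v$ by an independent coin flip, chosen so that the total probability that it ceases to be free is exactly $\pi(v)$.

Let $S$ be a subset of an edge $f$. By linearity, no other edge meets $S$ twice, and $f$ proposes a given colour with probability $O(1/k)$. So a colour that is free on $S$ remains so with probability $(1+O(1/k))\,q_{i+1}[S]/q_i[S]$.

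For a fixed colour $c$, the events that different edges propose $c$, and the coin flips for $c$, are independent. Taken over all colours, their indicators are negatively associated (see~\cite{DR}). Consider a sum $Y=\sum_cY_c$ in which each $Y_c$ is an increasing function of the indicators for $c$, or each is a decreasing function. Then $\mathbb E\exp(zY)\le\prod_c\mathbb E\exp(zY_c)$ for all real $z$. So Lemma~\ref{lem:chernoff} holds for such a sum, provided that it applies to each $Y_c$. We use it with $m=r$ and $\delta=1/\ell$. This shows that (N1) and (N2) persist unless a rare event occurs. For (N2), note that the sets $f\setminus\{v\}$ are disjoint, so a proposal affects at most $r$ terms.

Let $F(v)$ be the set of colours of $P$ that are not free at $v$ after step $T$. Given $U$ and $\Gamma$, put
\[
Y_i\coloneqq\sum_{u\in U}\sum_{c\in\Gamma}\frac{q_T(u)}{q_i(u)}\,\one[c\text{ is free at }u\text{ after step }i].
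\]
Then $Y_0-Y_T=F(U,\Gamma)-|\Gamma|\varphi'(U)$. Also $Y_i-Y_{i+1}=Y-\mathbb EY$, where $Y$ counts the pairs $(u,c)\in U\times\Gamma$ that cease to be free in step $i+1$, with weights $q_T(u)/q_{i+1}(u)\le1$. As $\mathbb EY\le4|\Gamma|\varphi'(U)/T$, with probability at least $1-2\exp(-t)$ we have
\[
|Y_i-Y_{i+1}|\le4|\Gamma|\varphi'(U)/(T\ell)+O(t\ell).
\]
Take $t=2k$ for the at most $4^k$ pairs with $U\subseteq N(v)$, and $t=O(\ell)$ when $U=\{v\}$ and $\Gamma$ is an interval. All failures at $v$ together form a rare event. Summing over $i$ gives (ii) and (iii).

Finally, order $\cA_{i+1}$, and let $f$ keep its proposal unless it lies in $X(f)$ or was proposed by a preceding neighbour. The colouring is proper. Given the preceding proposals, $f$ fails with probability at most $(\beta k+rk/T)/|A_i(f)|\le\gamma/3$. So the sequential Chernoff bound gives (i), again excluding only rare events.
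\end{proof}

\section{Colouring the graph edges}\label{sec:graph}

In this section we prove the following result on edge-colouring a graph with forbidden colours at its vertices. Neighbourhoods now refer to that graph.

\begin{lemma}\label{lem:graph}
Let $A\in\mathbb N$ and $1/k\ll\eta\ll\eps\le1/100$, where $k$ is also large in terms of $A$. Let $G$ be a graph, and let $\sigma,\varphi$ be functions on $V(G)$ with $0\le\sigma\le0.9$ and $0\le\varphi\le0.6\sigma$. Suppose that
\[
\deg_G(v)\le(k-\ell^{A+14})(1-\sigma(v))\qquad\text{for all }v.
\]
Suppose that $F$ is $(\varphi,\eta\sigma,\ell^A)$-balanced on $(3\eps k,k]$, $(0,\eta\sigma,\ell^A)$-balanced on $(\eps k,3\eps k]$, and $(0,\ell^{-2}\sigma,\ell^A)$-balanced on $[\eps k]$. Then $G$ has a proper edge-colouring from $[k]$ in which no edge at $v$ has a colour from $F(v)$.
\end{lemma}

We use the colours in decreasing order, a short interval at a time. The next lemma deals with one interval.

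\begin{lemma}\label{lem:phase}
There is an absolute constant $K$ such that the following holds. Let $\ell^{-2}\le\eta\ll1$, $L\ge1$ and $B\ge L\ell^{10}$. Let $J\subseteq[k]$ be an interval with largest element $d$ and size $m\in[d/(3\ell^2),d/\ell^2]$, and let $D\in[d/4,d]$ be an integer. Let $G$ be a graph, and suppose that for every $v$,
\[
\deg_G(v)\le(1-\sigma(v))D\in\mathbb N,\qquad B/D\le\sigma(v)\le0.95,\qquad0\le\varphi(v)\le0.75\sigma(v).
\]
Let $F$ be $(\varphi,\eta\sigma,L)$-balanced on $J$. Then there are edge-disjoint matchings $M_c$ $(c\in J)$, where $M_c$ covers no $v$ with $c\in F(v)$, after whose removal every $v$ has degree at most
\[
(1-\sigma(v))(D-m)+K\eta\sigma(v)m.
\]
\end{lemma}

\subsection{Proof of Lemma~\ref{lem:phase}}
Attach pendant edges so that every vertex $v$ of $G$ has degree exactly $(1-\sigma(v))D$. Call the new leaves \emph{dummies} and the other vertices \emph{real}. At dummies put $\sigma=B/D$, $\varphi=0$ and $F=\varnothing$. It suffices to ensure that every real $v$ is missed by at most $(1+O(\eta))\sigma(v)m$ of the matchings.

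We construct the matchings one at a time, deleting each from the graph. Below, $N(v)$ and $n(v)\coloneqq|N(v)|$ refer to the current graph, and $N_0(v)$ to the initial one. For real $v$ we always have
\begin{equation}\label{eq:basic}
0.04D\le n(v)\le D,\qquad\sigma(N(v))\ge B/25,\qquad\eta\sigma(v)m\ge L\ell^6/3.
\end{equation}
Let $K_1$ be a large absolute constant, to be chosen below, and put
\[
a_0\coloneqq\frac1{1-\sigma}\le20,\qquad q\coloneqq\frac{\sigma-\varphi}{1-\varphi}\le\sigma,\qquad q'\coloneqq(1+K_1\eta)q\le0.96.
\]
Note that $(1-\varphi)(1-q)=1-\sigma$. When colour $c$ is reached, let $\xi_c(v)$ be the least non-negative number such that, for both $g=a_0$ and $g=a_0(1-q')$,
\begin{equation}\label{eq:xi}
\Big|\sum_{u\in N(v)}g(u)\big(\one[c\in F(u)]-\varphi(u)\big)\Big|\le100\eta\,\sigma(N(v))+D\xi_c(v).
\end{equation}
Put $\xi'_c(v)\coloneqq\xi_c(v)+\xi_c(N(v))/D$ and $\xi''_c(v)\coloneqq\xi'_c(N(v))/D$. At dummies all three are defined to be zero.

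\begin{claim}\label{cl:xi}
However the matchings are chosen, the sums of $\xi_c(v)$, $\xi'_c(v)$ and $\xi''_c(v)$ over $c$ are $O(L\ell^3)$.
\end{claim}
\begin{claimproof}
It suffices to treat $\xi_c(v)$. Split the steps into $O(\ell/\eta)=O(\ell^3)$ periods, in each of which $\sigma(N(v))$ changes by a factor of at most $1+\eta$. Fix a period and a function $g$, and let $U$ be the neighbourhood of $v$ at the first step of the period. Let $\Gamma$ be the set of colours of the period for which the sum in~\eqref{eq:xi} exceeds $100\eta\sigma(N(v))$.

Replacing $N(v)$ by $U$ decreases that sum by at most $20\eta\sigma(N(v))$. Since $g=\int_0^{20}\one[g>t]\,dt$, (B1) shows that the sums over $U$, added over $c\in\Gamma$, are at most $20(\eta|\Gamma|\sigma(U)+Ld)$. So the total excess over $100\eta\sigma(N(v))$ in this period is at most $20Ld\le80LD$. Negative deviations are bounded in the same way, using the neighbourhood at the last step of the period.
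\end{claimproof}

In the step for colour $c$, each real $v$ will be \emph{chosen} independently with a probability $p_c(v)$ defined below. Let $z(v)$ be the number of times $v$ has been chosen so far, minus $(1+\eta)$ times the sum of these probabilities so far. Once $z(v)\ge\eta\sigma(v)m$, the vertex $v$ is \emph{dead}, and $p_c(v)=0$ from then on. All other vertices, including dummies, are \emph{live}. Put
\[
\Psi(z)\coloneqq\frac{10}{\eta}\log\big(1+\exp(\eta z/10)\big)\ge z_+.
\]
We maintain the following for every real $v$, after $i$ steps.
\begin{enumerate}[(I1)]
\item $v$ has been missed at most $2\sigma(v)m$ times.
\item The sum of $\Psi(z(u))$ over the real $u\in N_0(v)$ is $O((D+i\ell)/\eta)$.
\end{enumerate}

Consider step $i+1$, with colour $c$, and drop $c$ from the subscripts. Put $a(v)\coloneqq(D-i)/n(v)$ for real $v$, and $a\coloneqq a_0$ at dummies. By (I1), and as $m\le4\eta D$,
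\begin{equation}\label{eq:a}
a=a_0+O(\eta\sigma).
\end{equation}
By (I2), the dead neighbours of a real $v$ have total $\sigma$-value $O((D/m+\ell)/\eta^2)=O(\ell^6)$. Hence
\begin{equation}\label{eq:dead}
\text{they have total $\sigma$-value at most $\eta\sigma(N(v))$, and their number is at most $D/\ell^3$.}
\end{equation}
Let $V'\coloneqq\{v:c\notin F(v)\}$. For a weighting $x$ of the edges of $G[V']$, let $x(v)$ be the total weight at $v$.

\begin{claim}\label{cl:fractional}
There is a non-negative weighting $x$ of $G[V']$, with $x_{uv}=O(1/D)$ and $x(v)\le1$ throughout, such that every real $v\in V'$ with $\xi(v)\le0.01$ satisfies
\[
1-x(v)\le q'(v)+O(\xi''(v)),\qquad\text{and}\qquad x(v)=1\text{ if $v$ is dead.}
\]
\end{claim}
\begin{claimproof}
Put $\rho\coloneqq1+50\min\{\xi,0.01\}$ and $y_{uv}\coloneqq\rho(u)\rho(v)a(u)a(v)/(D-i)=O(1/D)$. Fix a real $v\in V'$, and write $N,n$ for $N(v),n(v)$. Thus $y_{uv}=\rho(u)\rho(v)a(u)/n$. Since $a_0(1-\varphi)=1+a_0(\sigma-\varphi)\ge1+\sigma/4$, \eqref{eq:xi} and~\eqref{eq:a} give
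\[
\sum_{u\in N\cap V'}a(u)\ge n+\sigma(N)/4-O(\eta)\sigma(N)-D\xi(v)\ge n(1-25\xi(v)).
\]
So $y(v)\ge1$ if $\xi(v)\le0.01$.

Let $\omega\coloneqq q'$ at live vertices and $\omega\coloneqq0$ at dead ones. We have $a_0(1-\varphi)(1-q')=1-K_1\eta a_0(\sigma-\varphi)\le1-K_1\eta\sigma/4$. So \eqref{eq:xi}--\eqref{eq:dead} give
\[
\sum_{u\in N\cap V'}a(u)(1-\omega(u))\le n-K_1\eta\sigma(N)/4+O(\eta)\sigma(N)+D\xi(v),
\]
where the implicit constant does not depend on $K_1$. Choose $K_1$ so that the right side is at most $n+D\xi(v)$. Restoring the factors $\rho$, we obtain an absolute constant $K_2$ with
\[
\sum_uy_{uv}(1-\omega(u))\le1+K_2\xi'(v).
\]

Define $\zeta_v(u)\coloneqq1-(1-\omega(u))(1-2K_2\xi'(v))_+$ for live $u$, and $\zeta_v(u)\coloneqq0$ for dead $u$. By~\eqref{eq:dead}, the $y$-weight $y_0$ from $v$ to dead vertices is at most $1/2$. Hence
\[
\sum_uy_{uv}(1-\zeta_v(u))\le y_0+(1-2K_2\xi'(v))_+\,(1-y_0+K_2\xi'(v))\le1.
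\]
Multiply $\zeta_v$ by a factor in $[0,1]$ so that the left side becomes exactly $\min\{1,y(v)\}$. For dummies $v$ put $\zeta_v\coloneqq0$. Finally, let
\[
x_{uv}\coloneqq y_{uv}(1-\zeta_v(u))(1-\zeta_u(v)).
\]
Then $x(v)\le1$ for all $v$. If $v$ is real and $\xi(v)\le0.01$, then $1-x(v)=\sum_uy_{uv}(1-\zeta_v(u))\,\zeta_u(v)$ is a weighted average of the numbers $\zeta_u(v)$, with weights $O(1/D)$. These numbers vanish if $v$ is dead, and are always at most $q'(v)+2K_2\xi'(u)$. The claim follows.
\end{claimproof}

Put $h(v)\coloneqq1-x(v)$. Call a real $v\in V'$ \emph{exempt} if $\xi(v)>0.01$ or $h(v)>0.97$. By Claims~\ref{cl:xi} and~\ref{cl:fractional}, a vertex is exempt for $O(L\ell^3)$ colours. For live, non-exempt real $v\in V'$ let
\[
p(v)\coloneqq(1+\eta)h(v)+\eta\sigma(v)\le1,
\]
and let $p(v)\coloneqq0$ for all other real $v$. Let $W\subseteq V'$ consist of the chosen vertices, the exempt vertices and the dummies, and let $T\coloneqq V'\setminus W$.

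\begin{claim}\label{cl:integral}
Excluding rare events, \textup{(I2)} persists and $G[V']$ has a matching that covers $T$.
\end{claim}
\begin{claimproof}
The derivative $\Psi'$ is increasing, lies in $(0,1)$, and satisfies $\Psi'(z+3)\le(1+\eta/3)\Psi'(z)$. So in this step $\Psi(z(u))$ increases by at most
\[
\Psi'(z(u)-2)\,\big((1+\eta/3)\one[u\text{ is chosen}]-(1+\eta)p(u)\big).
\]
By Lemma~\ref{lem:chernoff} with $\delta=\eta/3$, the sum of these terms over $N_0(v)$ is at most $O(\ell/\eta)$. This gives (I2).

For $v\in V'$ let $S(v)\coloneqq\sum_{u\in T}x_{uv}/x(u)$. Then
\[
x(v)-S(v)=\sum_{u\text{ exempt or dummy}}x_{uv}+\sum_{\text{other }u}\frac{x_{uv}}{x(u)}\big(\one[u\in W]-h(u)\big).
\]
In the second sum the weights are $O(1/D)$, and dead vertices contribute $0$. By Lemma~\ref{lem:chernoff} with $\delta=\eta/2$, we may assume that every real $v\in V'$ satisfies
\[
x(v)-S(v)\ge\frac{\eta B}{2D}\sum_{u\text{ live}}x_{uv}-O\Big(\frac{\ell}{\eta D}\Big).
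\]
If $x(v)\ge0.03$, then the sum here is at least $0.02$ by~\eqref{eq:dead}, so $x(v)-S(v)\ge\ell/D$. This applies to all $v\in T$. If $x(v)<0.03$, or if $v$ is a dummy, then $S(v)\le0.03+o(1)$. So $S(v)\le1$ for all $v\in V'$.

Define a weighting $x^*$ as follows. For $u,v\in T$ let $x^*_{uv}\coloneqq x_{uv}/(x(u)x(v))$. For $v\in T$ and $u\in W$ let $x^*_{uv}\coloneqq t_vx_{uv}/x(v)$, where $t_v\sum_{u\in W}x_{uv}=x(v)-S(v)$. Here $t_v\in[0,1]$, since $\sum_{u\in T}x_{uv}\le S(v)\le x(v)$. Edges inside $W$ get weight $0$. Then $x^*(v)=1$ for $v\in T$, and $x^*(u)\le S(u)\le1$ for $u\in W$. Every $v\in T$ sends weight at least $\ell/D$ to $W$, and all weights are at most $K_3/D$ for an absolute constant $K_3$.

Let $X\subseteq V'$, and let $Q\subseteq T$ be a component of $G[V']-X$. We show that $Q$ sends weight at least $1$ to $X$. This is clear if $|Q|=1$. If $2\le|Q|\le D/(2K_3)$, then each vertex of $Q$ sends at least $1/2$ to $X$. If $Q$ is larger, then it sends at least $|Q|\ell/D\ge1$ to its neighbours in $W$, all of which lie in $X$. Since $X$ receives weight at most $|X|$, there are at most $|X|$ such components. Lemma~\ref{lem:tutte} gives the matching.
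\end{claimproof}

Let $M_c$ be this matching. A real vertex $v$ is missed only if $c\in F(v)$, or $v$ is exempt, or $v$ is chosen. Let $f\coloneqq|F(v)\cap J|$. By Claims~\ref{cl:xi} and~\ref{cl:fractional} and by~\eqref{eq:basic}, at any stage
\[
\sum_cp_c(v)\le q(v)(m-f)+O(\eta)\sigma(v)m.
\]
By the definition of a dead vertex, $v$ is chosen at most $(1+\eta)\sum_cp_c(v)+\eta\sigma(v)m+1$ times. So at any stage, the number of times that $v$ has been missed is at most $f+q(v)(m-f)+O(\eta)\sigma(v)m$. This expression increases with $f$, and (B2) gives $f\le\varphi(v)m+O(\eta)\sigma(v)m$. As $\varphi+q(1-\varphi)=\sigma$, it is at most $(1+O(\eta))\sigma(v)m$. This maintains (I1) and proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:graph}}
Let $B\coloneqq\lceil\ell^{A+10}\rceil$. Working downwards from $k$, split each of the three intervals of colours into consecutive intervals $J$ with $\max J/(3\ell^2)\le|J|\le\max J/\ell^2$, for as long as they are needed. We use $O(\ell^3)$ such intervals. When the unused colours are $[d]$, we maintain that the uncoloured edges satisfy
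\[
\deg(v)\le(d-R)(1-\kappa\sigma(v))\qquad\text{for all }v,
\]
where $\kappa\in[0.8,1]$ and $\ell^{A+14}/2\le R\le\ell^{A+14}$. Initially $d=k$, $\kappa=1$ and $R=\lfloor\ell^{A+14}\rfloor$.

Suppose that $d-R\ge d/4$, and let $J$ be the next interval, of size $m$. Put $D\coloneqq d-R+B$, and define $\sigma'(v)$ by $(1-\sigma'(v))D=\lfloor(d-R)(1-\kappa\sigma(v))\rfloor$. Then $\max\{B/D,\kappa\sigma\}\le\sigma'\le0.95$, and in particular $\varphi\le0.75\sigma'$. Let $\eta_J\coloneqq2\ell^{-2}$ if $J\subseteq[\eps k]$, and $\eta_J\coloneqq2\eta$ otherwise. Apply Lemma~\ref{lem:phase} with $\sigma'$, $\eta_J$ and $\ell^A$ in place of $\sigma$, $\eta$ and $L$, and with $0$ in place of $\varphi$ if $J\subseteq[3\eps k]$. Colour each $M_c$ with $c$. As $D-m\ge d/5$, the degree bound now holds with $d,R,\kappa$ replaced by
\[
d-m,\qquad R-B,\qquad\kappa(1-5K\eta_Jm/d).
\]
Over the whole process, $R$ decreases by $O(B\ell^3)$ and $\kappa$ decreases by $O(\eta\log(1/\eps)+1/\ell)$. So both stay in the stated ranges.

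We stop when $d-R<d/4$. At this point $R\le d\le4R/3$, and the uncoloured edges form a graph of maximum degree less than $d/4$. By (B2), $|F(v)\cap[d]|\le d/10$ for every $v$. So each remaining edge has at least $0.8d$ permitted colours in $[d]$ and fewer than $d/2$ uncoloured neighbours, and we finish greedily.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose constants
\[
1/k_0\ll\beta_2\ll\gamma_2\ll1/r_0\ll\beta_1\ll\gamma_1,1/r_1\ll\eta\ll\eps\ll1.
\]
Call an edge \emph{small} if $3\le|e|\le r_1$, \emph{medium} if $r_1<|e|\le r_0$, and \emph{large} if $|e|>r_0$. Let $s$ be as in Section~\ref{sec:overview}, and put $\sigma\coloneqq0.9s/k$. Begin by colouring the large edges using Lemma~\ref{lem:large}.

A small edge $f$ meets at most $r_1k/r_0\le\beta_1k$ large edges. Let $X(f)$ be the set of their colours. Apply Lemma~\ref{lem:nibble} to the small edges, with $P=(3\eps k,k]$ and parameters $\beta_1,\gamma_1,r_1$. This is possible as at most $s(v)/2<k/2$ small edges contain $v$. We obtain sets $F_1(v)$ that are $(\varphi,\gamma_1\varphi,\tO(1))$-balanced on $(3\eps k,k]$, where $\varphi\le0.54s/k=0.6\sigma$.

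Next consider the medium edges together with the uncoloured small edges. At most $(1/r_1+\gamma_1)s(v)+\tO(1)$ of them contain $v$. So far only huge edges have colours in $[3\eps k]$, and an edge of size at most $r_0$ meets $O(r_0\sqrt k)$ huge edges. So we can apply Lemma~\ref{lem:nibble} with $P=(2\eps k,3\eps k]$ and parameters $\beta_2,\gamma_2,r_0$, avoiding the colours of huge neighbours. The resulting sets $F_2(v)$ are $(\eta s/k)$-sparse.

At most $\gamma_2s(v)+\tO(1)$ edges of size at least three at $v$ are still uncoloured. So each such edge has at most $\eps k/4$ neighbours of this kind, and always has at least $R\coloneqq\eps k/2$ available colours in $(\eps k,2\eps k]$. Give these edges random labels from $[\ell^6]$ so that each has $O(k/\ell^6)$ neighbours with the same label. Colour them from $(\eps k,2\eps k]$, one label at a time, using Propositions~\ref{prop:round} and~\ref{prop:potential}. Each of them has at most $r_0$ vertices in any set $U$, and $r_0\gamma_2/\eps$ is much smaller than $\eta$. So Proposition~\ref{prop:potential} shows that they are $(\eta s/k)$-sparse.

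Let $F(v)$ consist of $F_1(v)$, $F_2(v)$ and all colours used at $v$ so far. By the remark after Definition~\ref{def:balanced}, there is an absolute constant $A$ such that $F$ satisfies the three balance conditions of Lemma~\ref{lem:graph}, with $4\eta$ in place of $\eta$. Let $C\coloneqq A+15$, and let $G$ be the graph formed by the edges of size two. We have $\deg_G(v)\le k-s(v)$ and $\deg_G(v)\le k-\ell^C$. Hence
\[
\deg_G(v)\le k-0.9s(v)-0.1\ell^C\le(k-\ell^{A+14})(1-\sigma(v)).
\]
So Lemma~\ref{lem:graph} extends the colouring to $G$. Finally, as $\Delta(\cH)\le k$, the edges of size one can be coloured greedily.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:additive} and~\ref{cor:dual}]
If $\cH$ is as in Conjecture~\ref{conj}, then $\Delta(\cH)<k$. For large $k$, Corollary~\ref{cor:additive}(i) follows by applying Theorem~\ref{thm:main} with $k+\lceil2(\log k)^C\rceil$ in place of $k$. For bounded $k$, use the greedy bound $\chi'(\cH)\le k^2$. For (ii), a vertex in $g$ edges of size two has degree at most $g+(k-1-g)/2$, which is at most $k-(\log k)^C$.

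For Corollary~\ref{cor:dual}, apply Theorem~\ref{thm:main} to the hypergraph on $[n]$ that has an edge $\{i:v\in V(G_i)\}$ for each vertex $v$ of $\bigcup_iG_i$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Berge} C.~Berge, \emph{On the chromatic index of a linear hypergraph and the Chv\'atal conjecture}, Ann. New York Acad. Sci. \textbf{555} (1989), 40--44.
\bibitem{BFH1} A.~Bretto, A.~Faisant and F.~Hennecart, \emph{The Berge--F\"uredi conjecture on the chromatic index of hypergraphs with large hyperedges}, arXiv:2403.06850.
\bibitem{BFH2} A.~Bretto, A.~Faisant and F.~Hennecart, \emph{About Berge--F\"uredi's conjecture on the chromatic index of hypergraphs}, arXiv:2403.09518.
\bibitem{CL} W.~I.~Chang and E.~L.~Lawler, \emph{Edge coloring of hypergraphs and a conjecture of Erd\H os, Faber, Lov\'asz}, Combinatorica \textbf{8} (1988), 293--295.
\bibitem{DR} D.~Dubhashi and D.~Ranjan, \emph{Balls and bins: a study in negative dependence}, Random Structures Algorithms \textbf{13} (1998), 99--124.
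\bibitem{Finner} H.~Finner, \emph{A generalization of H\"older's inequality and some probability inequalities}, Ann. Probab. \textbf{20} (1992), 1893--1901.
\bibitem{Furedi} Z.~F\"uredi, \emph{The chromatic index of simple hypergraphs}, Graphs Combin. \textbf{2} (1986), 89--92.
\bibitem{GLSS} D.~Gavinsky, S.~Lovett, M.~Saks and S.~Srinivasan, \emph{A tail bound for read-$k$ families of functions}, Random Structures Algorithms \textbf{47} (2015), 99--108.
\bibitem{Kahn92} J.~Kahn, \emph{Coloring nearly-disjoint hypergraphs with $n+o(n)$ colors}, J. Combin. Theory Ser. A \textbf{59} (1992), 31--39.
\bibitem{Kahn96} J.~Kahn, \emph{Asymptotically good list-colorings}, J. Combin. Theory Ser. A \textbf{73} (1996), 1--59.
\bibitem{EFL} D.~Y.~Kang, T.~Kelly, D.~K\"uhn, A.~Methuku and D.~Osthus, \emph{A proof of the Erd\H os--Faber--Lov\'asz conjecture}, Ann. of Math. \textbf{198} (2023), 537--618.
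\bibitem{survey} D.~Y.~Kang, T.~Kelly, D.~K\"uhn, A.~Methuku and D.~Osthus, \emph{Graph and hypergraph colouring via nibble methods: a survey}, European Congress of Mathematics, EMS Press, 2023; arXiv:2106.13733.
\bibitem{tEFL} D.~Y.~Kang, T.~Kelly, D.~K\"uhn, A.~Methuku and D.~Osthus, \emph{Solution to a problem of Erd\H os on the chromatic index of hypergraphs with bounded codegree}, arXiv preprint, 2021.
\bibitem{LP} L.~Lov\'asz and M.~D.~Plummer, \emph{Matching Theory}, North-Holland, 1986.
\bibitem{MR00} M.~Molloy and B.~Reed, \emph{Near-optimal list colorings}, Random Structures Algorithms \textbf{17} (2000), 376--402.
\bibitem{MRbook} M.~Molloy and B.~Reed, \emph{Graph Colouring and the Probabilistic Method}, Springer, 2002.
\bibitem{PS} N.~Pippenger and J.~Spencer, \emph{Asymptotic behavior of the chromatic index for hypergraphs}, J. Combin. Theory Ser. A \textbf{51} (1989), 24--42.
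\bibitem{Vizing} V.~G.~Vizing, \emph{On an estimate of the chromatic class of a $p$-graph}, Diskret. Analiz \textbf{3} (1964), 25--30.
\end{thebibliography}

\end{document}
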